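\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{iso_thm}{Isomorphism Theorem~\ref{thm:isomorphism}}
\newtheorem*{univ_cor}{Universality Corollary~\ref{cor:universality}}
\newtheorem*{ball_thm}{Unit Ball Theorem~\ref{thm:unit_ball}}
\newtheorem*{thurston_thm}{Thurston Norm Theorem~\ref{thm:thurston}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{subsection}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\id{\textnormal{id}}
\newcommand\scl{\textnormal{scl}}
\newcommand\area{\textnormal{area}}
\newcommand\im{\textnormal{im}}
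\newcommand\Out{\textnormal{Out}}
\newcommand\Flow{\mathcal Z}

\begin{document}

\title{Universality of scl and the Banach space $H^2_b$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the second bounded cohomology of a nonelementary hyperbolic group as a Banach
space. It is isomorphic to Johnson's space $J$, the $\ell^\infty$ sum of a dense sequence of finite
dimensional normed spaces. The same holds for mapping class groups, for $\Out(F_n)$, and for every
countable group with an acylindrically hyperbolic quotient, with a universal bound on the
distortion. It also holds for the space of homogeneous quasimorphisms modulo homomorphisms.

Thus for all these groups $H^2_b$ contains a complemented copy of the dual of every separable Banach
space, fails the approximation property, and is not isomorphic to $\ell^\infty$ or to any other Banach
lattice. Dually, every symmetric convex body is approximated up to scale, as closely as one likes,
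by the unit ball of stable commutator length on the span of finitely many group elements. The proof
passes through the covers of a fibered hyperbolic $3$-manifold, and gives an analogous
statement for the Thurston norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper identifies the Banach space $H^2_b(G)$ when $G$ is a nonelementary
hyperbolic group, or more generally a countable acylindrically hyperbolic group. The answer
does not depend on $G$, and it is as complicated as the second bounded cohomology of a countable
group can possibly be.

\subsection{Bounded cohomology as a Banach space}

Brooks \cite{Brooks} used counting quasimorphisms to show that the second bounded cohomology of a
nonabelian free group is infinite dimensional. This was extended to hyperbolic groups by
Epstein--Fujiwara \cite{Epstein_Fujiwara} and to mapping class groups by Bestvina--Fujiwara
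\cite{Bestvina_Fujiwara}. It is now known for all acylindrically hyperbolic groups; see
Hull--Osin \cite{Hull_Osin} and Osin \cite{Osin}.

Dimension records very little about $H^2_b(G)$. In degree $2$ the Gromov seminorm is a norm
\cite{Matsumoto_Morita}, so $H^2_b(G)$ is a Banach space, and one would like to know {\em which} Banach
space it is. Even for the free group $F_2$ the available information is partial. Rolli \cite{Rolli}
found copies of $\ell^\infty$ in $H^2_b(F_2)$. Grigorchuk \cite{Grigorchuk} expanded every homogeneous
quasimorphism as an infinite linear combination of counting quasimorphisms, and so presented
$H^2_b(F_2)$ as a space of sequences. There are sufficient conditions for a sequence to belong to
this space (see e.g.\ \cite{Fournier_Facio}), but they do not describe it.
As far as we know, the isomorphism type of $H^2_b(G)$ has not previously been found for any
acylindrically hyperbolic group $G$.

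\subsection{Typical and atypical unit balls}

Let $Q(G)$ be the space of homogeneous quasimorphisms on $G$. The quotient $Q(G)/H^1(G)$ is
the part of $H^2_b(G)$ that dies in ordinary cohomology. It is also the dual of a space $B_1^H(G)$
of formal sums of group elements, normed by {\em stable commutator length} ($\scl$). So one can
study its geometry by looking at the unit ball of $\scl$ in finite dimensional subspaces.
In a free group these balls are rational polyhedra, by Calegari \cite{Calegari_rational}.

Calegari--Maher \cite{Calegari_Maher} drew attention to the lack of knowledge about this Banach
geometry, and explored it along {\em random} subspaces. They showed that in hyperbolic
groups and mapping class groups, the restriction of $\scl$ to the span of finitely many independent
random walks is, with high probability, within a bounded factor of a rescaled $\ell^1$ norm. For random
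words in a free group, Calegari--Walker \cite{Calegari_Walker} showed that the factor tends to $1$.

All of this is consistent with the simplest guess, namely that $B_1^H(G)$ looks like $\ell^1$ and
that $H^2_b(G)$ is isomorphic to $\ell^\infty$. We will see that the guess is wrong. Up to an arbitrarily
small error, the atypical subspaces are subject to no restriction at all.

\subsection{Johnson's space}

Choose a sequence $E_1,E_2,\ldots$ of finite dimensional normed spaces that approximates
every finite dimensional normed space arbitrarily well, and let
$$J:=\Bigl(\bigoplus_n E_n\Bigr)_{\ell^\infty}$$
be the space of bounded sequences $(v_n)$ with $v_n\in E_n$. This space, often denoted $C_\infty$,
was studied by Johnson \cite{Johnson}. Up to isomorphism it does not depend on the sequence. It is
the dual of a separable Banach space, and it contains a complemented copy of every such dual. These
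two properties characterize it.

For countable $G$, the space $H^2_b(G)$ is the dual of a separable space. So in order to identify it
with $J$, one has to find all finite dimensional normed spaces inside it, simultaneously, and
{\em with uniformly bounded projections onto them}.

\subsection{Fibered $3$-manifolds}

Independent quasimorphisms are easy to produce, and they span copies of $\ell^\infty$. Every finite
dimensional normed space is nearly a subspace of $\ell^\infty$, but usually there is no
projection onto it of moderate norm. What is needed is a mechanism that forces {\em every} bounded class
to satisfy a prescribed system of linear equations, while still allowing all bounded solutions to
occur.

A $3$-manifold provides one. The periods of a $2$-dimensional class over the boundary components of a
compact piece add up to zero. If we glue copies of one piece together in the pattern of a graph, the periods of
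a bounded class form a bounded flow on the graph, and hyperbolic geometry shows that every bounded flow
arises. We show that spaces of flows are already universal. If the $3$-manifold covers a fibered
one, its fundamental group differs from a free group only by two cyclic extensions, and the
bounded classes survive in the free group. From there they can be carried to any acylindrically
hyperbolic group.

\subsection{Summary of results}

In \S~\ref{sec:background} we recall what we need about quasimorphisms and about Banach spaces.
Nothing in that section is new.

In \S~\ref{sec:flows} we use periodic hyperplane arrangements to realize an arbitrary finite
dimensional normed space as a complemented subspace of the space of flows on a finite graph.
In \S~\ref{sec:manifolds} we convert flows into bounded classes on covers of a fixed hyperbolic
$3$-manifold, and then into quasimorphisms on a free group. This step uses Agol's theorem \cite{Agol}.
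In \S~\ref{sec:extension} we combine this with the extension theorem of Hull--Osin to prove our main result.

\begin{iso_thm}
There is a universal constant $C$ with the following property. Let $G$ be a countable group which
has an acylindrically hyperbolic quotient. Then $H^2_b(G)$ and $Q(G)/H^1(G)$ are both $C$-isomorphic
to Johnson's space $J$.
\end{iso_thm}

Here two normed spaces are {\em $C$-isomorphic} if there is a linear bijection $T$ between them with
$\|T\|\,\|T^{-1}\|\le C$. The theorem applies to the following groups, among many others
(see \cite{Osin}):
\begin{enumerate}
\item nonelementary hyperbolic groups, including nonabelian free groups, and nonelementary
relatively hyperbolic groups;
\item mapping class groups of closed oriented surfaces of positive genus;
\item $\Out(F_n)$ for $n\ge 2$;
\item nonabelian braid groups and nonabelian right-angled Artin groups.
\end{enumerate}

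In \S~\ref{sec:balls} we draw some geometric conclusions. The last item of the following corollary
says that membership in Grigorchuk's space of sequences cannot be decided from the sizes of the
coefficients, and that no change of coordinates will help.

\begin{univ_cor}
Let $G$ be as in the Isomorphism Theorem, and let $Y$ be $H^2_b(G)$ or $Q(G)/H^1(G)$. Then
\begin{enumerate}
\item $Y$ contains a complemented copy of the dual of every separable Banach space;
\item $Y$ fails the approximation property;
\item $Y$ is not isomorphic to a complemented subspace of a Banach lattice;
\item if $a_1,a_2,\ldots$ are bounded linear functionals that separate the points of $Y$, there are
$y\in Y$ and numbers $t_n$ with $|t_n|\le |a_n(y)|$, such that no $y'\in Y$ has $a_n(y')=t_n$ for
all $n$.
\end{enumerate}
\end{univ_cor}

The next theorem is the counterpart, for atypical elements, of the random norm ball theorems of
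\cite{Calegari_Maher} and \cite{Calegari_Walker}.

\begin{ball_thm}
Let $G$ be as in the Isomorphism Theorem. For every norm $\|\cdot\|$ on $\R^d$ and every $\epsilon>0$
there are elements $g_1,\ldots,g_d\in[G,G]$ and a number $\lambda>0$ such that
$$\lambda\|t\|\le \scl\Bigl(\sum_i t_ig_i\Bigr)\le(1+\epsilon)\lambda\|t\| \quad\text{for all } t\in\R^d.$$
\end{ball_thm}

The construction also has a consequence for $3$-manifolds themselves.

\begin{thurston_thm}
Let $N$ be a closed oriented hyperbolic $3$-manifold. For every finite dimensional normed space $E$
and every $\epsilon>0$ there is a finite cover $M$ of $N$ such that $H_2(M;\R)$, with the Thurston
norm, has a subspace $(1+\epsilon)$-isomorphic to $E$.
\end{thurston_thm}

We determine $H^2_b(G)$ up to isomorphism, not up to isometry. Some questions that remain are
collected in \S~\ref{subsec:questions}.

\section{Quasimorphisms and Banach spaces}\label{sec:background}

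Groups are discrete, and all coefficients and normed spaces are real. Our reference for
quasimorphisms and $\scl$ is \cite{Calegari_scl}.

\subsection{Bounded cohomology and scl}

A function $\phi:G\to\R$ is a {\em quasimorphism} if its {\em defect}
$$D(\phi):=\sup_{g,h}|\phi(gh)-\phi(g)-\phi(h)|$$
is finite. It is {\em antisymmetric} if $\phi(g^{-1})=-\phi(g)$ for all $g$, and {\em homogeneous} if
$\phi(g^n)=n\phi(g)$ for all $g$ and all $n\in\Z$. The {\em homogenization}
$\overline\phi(g):=\lim_n\phi(g^n)/n$ of a quasimorphism is a homogeneous quasimorphism. It depends
linearly on $\phi$, and $D(\overline\phi)\le 2D(\phi)$. We give $Q(G)/H^1(G)$ the norm $2D$.

Let $B_1(G)$ be the space of finite formal real combinations of elements of $G$ that vanish in
$H_1(G;\R)$. Let $B_1^H(G)$ be its quotient by the span of the elements $g^n-ng$ and $hgh^{-1}-g$.
Stable commutator length extends from $[G,G]$ to a seminorm on $B_1^H(G)$.

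The bounded cohomology $H^*_b(G)$ \cite{Gromov} is the cohomology of the bounded bar complex
$\ell^\infty(G^n)$, with the quotient seminorm.

\begin{theorem}[\cite{Calegari_scl}, Ch.~2]\label{thm:background}
Let $G$ be a group.
\begin{enumerate}
\item The map $\phi\mapsto[\delta\phi]$ identifies $Q(G)/H^1(G)$ with the kernel of
$H^2_b(G)\to H^2(G)$, and $D(\phi)/2\le\|[\delta\phi]\|\le D(\phi)$.
\item (Bavard duality) Evaluation identifies $Q(G)/H^1(G)$ isometrically with the dual of
$(B_1^H(G),\scl)$. In particular $\scl(c)=\sup_\phi \phi(c)/2D(\phi)$.
\end{enumerate}
\end{theorem}

If $F$ is free then $H^2(F)=0$, so $Q(F)/H^1(F)$ is $2$-isomorphic to $H^2_b(F)$.

\begin{lemma}\label{lem:separable_predual}
If $G$ is countable, then $H^2_b(G)$ and $Q(G)/H^1(G)$ are isometric to duals of separable Banach spaces.
\end{lemma}
\begin{proof}
For $Q/H^1$ this is Bavard duality, since $B_1^H(G)$ has countable dimension.

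The coboundary maps of the bounded bar complex are adjoint to the boundary maps
$\partial_n:\ell^1(G^n)\to\ell^1(G^{n-1})$. For $f\in\ell^\infty(G)$ we have
$\delta f(g,g)=2f(g)-f(g^2)$, and hence $\|\delta f\|\ge\|f\|$. So the space of $2$-coboundaries is
closed, and by the closed range theorem it is the annihilator of $\ker\partial_2$. The space of
$2$-cocycles is the annihilator of $\im\,\partial_3$. Therefore $H^2_b(G)$ is the dual of the
separable space $\ker\partial_2/\overline{\im\,\partial_3}$.
\end{proof}

For a manifold $M$, we write $H^*_b(M)$ for the cohomology of the complex of bounded singular
cochains. If $M$ is connected, this is isometrically isomorphic to $H^*_b(\pi_1(M))$ \cite{Gromov}.
The {\em Gromov seminorm} $\|z\|_1$ of a class $z\in H_2(M;\R)$ is the infimum of the $\ell^1$ norms
of the cycles representing it, and $|\langle\alpha,z\rangle|\le\|\alpha\|\,\|z\|_1$ for
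$\alpha\in H^2_b(M)$.

\subsection{Complemented subspaces}

\begin{definition}
For normed spaces $X$ and $Y$, we write $X\prec_C Y$ if there are linear maps $A:X\to Y$ and
$B:Y\to X$ with $BA=\id$ and $\|A\|\,\|B\|\le C$.
\end{definition}

In this case $AB$ is a projection of norm at most $C$ onto a subspace of $Y$ that is $C$-isomorphic
to $X$. If $X\prec_C Y$ and $Y\prec_{C'}Z$ then $X\prec_{CC'}Z$. If $X_n\prec_C Y_n$ for all $n$,
then the $\ell^\infty$ sums satisfy the same relation.

Call a norm on $\R^d$ {\em integral} if it has the form $\|v\|=\max_i|\xi_i(v)|$ for finitely many
nonzero linear forms $\xi_i$ with integer coefficients. Every finite dimensional normed space is
$(1+\epsilon)$-isomorphic to $\R^d$ with an integral norm, for any $\epsilon>0$.

\begin{definition}
Let $E_1,E_2,\ldots$ be a list of all the spaces $\R^d$, $d\ge1$, with all their integral norms, in
which each occurs infinitely often. {\em Johnson's space} $J$ is the $\ell^\infty$ sum of the $E_n$.
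\end{definition}

Note that $J$ is isometric to $J\oplus_\infty J$, and to the space $\ell^\infty(J)$ of bounded
sequences in $J$. We include the short proofs of the two classical facts about $J$ that we use.

\begin{lemma}[Johnson \cite{Johnson}]\label{lem:johnson}
If $X$ is a separable Banach space, then $X^*\prec_2 J$.
\end{lemma}
\begin{proof}
Assume $X\ne0$, and choose nonzero finite dimensional subspaces $X_1\subset X_2\subset\cdots$ with
dense union. Let $V$ be the $\ell^\infty$ sum of the $X_n^*$. Each $X_n^*$ is $2$-isomorphic to
infinitely many terms of our list, so $V\prec_2J$.

Restriction defines a map $A:X^*\to V$. Fix a nonprincipal ultrafilter. For $(\xi_n)\in V$, let
$B(\xi_n)$ be the functional whose value on $x\in\bigcup X_n$ is the ultralimit of $\xi_n(x)$.
Both maps have norm at most $1$, and $BA=\id$.
\end{proof}

\begin{lemma}[Pe\l czy\'nski decomposition \cite{Pelczynski}]\label{lem:decomposition}
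For each $C$ there is $C'$ such that any Banach space $Y$ with $Y\prec_CJ$ and $J\prec_CY$ is
$C'$-isomorphic to $J$.
\end{lemma}
\begin{proof}
Write $\cong$ for an isomorphism whose distortion is bounded in terms of $C$. There are spaces $U$, $V$
with $J\cong Y\oplus U$ and $Y\cong J\oplus V$. Then
$$J\cong\ell^\infty(Y)\oplus\ell^\infty(U)\cong Y\oplus\ell^\infty(Y)\oplus\ell^\infty(U)\cong Y\oplus J,$$
while $Y\cong J\oplus V\cong J\oplus J\oplus V\cong J\oplus Y$.
\end{proof}

\section{Flows on graphs}\label{sec:flows}

In this section we find $J$ as a complemented subspace of a space that is defined by very simple
linear equations.

\subsection{Bounded flows}

Our graphs are countable and locally finite, and may have loops and multiple edges.

\begin{definition}
A {\em flow} on a graph $\Gamma$ is a real function $f$ on the oriented edges which changes sign when
an edge is reversed, and whose sum over the oriented edges leaving any vertex is zero. We write
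$\Flow(\Gamma)$ for the Banach space of bounded flows, with the supremum norm.
\end{definition}

We often specify a flow by its values on one chosen orientation of each edge. By adding up the
conditions at the vertices, one sees that the total flow out of any finite set of vertices is zero.

\subsection{Periodic hyperplane arrangements}

\begin{proposition}\label{prop:arrangement}
Let $E$ be $\R^d$ with an integral norm. Then there is a finite connected graph $\Gamma$ with
$E\prec_2\Flow(\Gamma)$.
\end{proposition}
\begin{proof}
Write $\|v\|=\max_i|\xi_i(v)|$. After discarding redundant forms, we may assume that no two of the
$\xi_i$ are proportional. Call the hyperplanes $\xi_i=k$, for $k\in\Z$, the {\em walls of type $i$}.
The walls form a locally finite arrangement, invariant under $\Z^d$. Since the $\xi_i$ span the dual
space, the walls cut $\R^d$ into compact convex polytopes, which we call {\em cells}.

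Let $\Gamma_0$ be the dual graph of this decomposition, modulo $\Z^d$. It has a vertex for each orbit
of cells and an edge for each orbit of facets, and it is finite and connected. Each facet $e$ lies in
exactly one wall, whose type we denote by $i(e)$. Orient the edge $e$ in the direction in which
$\xi_{i(e)}$ increases, and let $e^-$, $e^+$ be its initial and terminal vertices. Give it the weight
$$m(e):=\area(e)/|\xi_{i(e)}|,$$
where $\area$ is $(d-1)$-dimensional Euclidean volume and $|\cdot|$ is the Euclidean norm.

The map $\xi_j:\R^d/\Z^d\to\R/\Z$ has gradient of constant length $|\xi_j|$, and its fibers are
translates of one another. By the coarea formula each fiber has area $|\xi_j|$. The fiber over $0$ is
the union of the facets of type $j$, so
\begin{equation}\label{eq:total_weight}
\sum_{i(e)=j}m(e)=1\quad\text{for every }j.
\end{equation}

{\em From vectors to flows.} The flux of a constant vector field $v$ through the facet $e$ is
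$$f_v(e):=m(e)\,\xi_{i(e)}(v).$$
By the divergence theorem applied to each cell, $f_v$ is a flow on $\Gamma_0$. It is linear in $v$,
and $|f_v(e)|\le m(e)\|v\|$.

{\em From flows to vectors.} Mark a point in the interior of each cell, in a $\Z^d$-invariant way.
For a facet $e$, let $u(e)\in\R^d$ be the vector from the marked point on its negative side to the
marked point on its positive side. For a vertex $x$ of $\Gamma_0$, let $h_j(x)$ be the fractional
part of the value of $\xi_j$ at the marked point of any cell representing $x$. This is well defined
because $\xi_j$ has integer coefficients.

When we cross $e$, the integer part of $\xi_j$ increases by $1$ if $i(e)=j$, and otherwise it does not
change. Hence $\xi_j(u(e))=\delta_{i(e),j}+h_j(e^+)-h_j(e^-)$. If $f$ is a flow then
$\sum_ef(e)(h_j(e^+)-h_j(e^-))=0$, and therefore
\begin{equation}\label{eq:recover}
\xi_j\Bigl(\sum_ef(e)u(e)\Bigr)=\sum_{i(e)=j}f(e)\quad\text{for every flow $f$ on $\Gamma_0$.}
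\end{equation}

{\em Removing the weights.} Let $N$ be the number of edges of $\Gamma_0$. Form $\Gamma$ by replacing each
edge $e$ with $k(e):=\lceil Nm(e)\rceil$ parallel copies. For $v\in E$, let $Av$ be the flow with value
$Nf_v(e)/k(e)$ on every copy of $e$. Then $\|Av\|\le\|v\|$.

For $f\in\Flow(\Gamma)$, let $f_0(e)$ be the sum of $f$ over the copies of $e$. This is a flow on
$\Gamma_0$, and we put $Bf:=\frac1N\sum_ef_0(e)u(e)$. By \eqref{eq:recover} and \eqref{eq:total_weight},
$$|\xi_j(Bf)|\le\frac{\|f\|}N\sum_{i(e)=j}\bigl(Nm(e)+1\bigr)\le2\|f\|
\quad\text{and}\quad
\xi_j(BAv)=\sum_{i(e)=j}m(e)\xi_j(v)=\xi_j(v).$$
These hold for every $j$, so $\|B\|\le2$ and $BA=\id$.
\end{proof}

\begin{example}
Let $\|(x,y)\|=\max(|x|,|y|,|x+y|)$. The walls cut the plane into triangles. There are two orbits of
triangles and three orbits of sides, so $\Gamma_0$ is a theta graph, and all the weights equal $1$. The
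unit ball of $\Flow(\Gamma_0)$ is the hexagon we started with.
\end{example}

\begin{remark}
Prescribing a norm by means of thin periodic layers is a familiar idea in the homogenization of surface
energies; compare \cite{Ambrosio_Braides}. One can also regard Proposition~\ref{prop:arrangement} as a
divergence-free analog of the fact that a finite dimensional space is complemented in the predual of
its space of Lipschitz functions \cite{Lindenstrauss,Godefroy_Kalton}.
\end{remark}

\subsection{Lowering the valence}

The graphs just constructed have vertices of large valence, and we will need a uniform bound. Call a
graph {\em subcubic} if it has no loops and every vertex has valence at most $3$.

\begin{lemma}\label{lem:subcubic}
For every connected graph $\Gamma$ with at least one edge, there is a connected subcubic graph $\Gamma'$ with
$\Flow(\Gamma)\prec_2\Flow(\Gamma')$. If $\Gamma$ is finite then so is $\Gamma'$.
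\end{lemma}
\begin{proof}
Let $e_1,\ldots,e_k$ be the oriented edges leaving a vertex $x$. Replace $x$ by $k^2$ new vertices
$(i,j)$, where $1\le i,j\le k$. Join $(i,j)$ to $(i,j+1)$ for $j<k$, join $(i,j)$ to $(j,i)$ for $i<j$,
and attach the initial end of $e_i$ to $(i,1)$. Doing this at every vertex gives a connected subcubic
graph $\Gamma'$.

The total flow out of the $k^2$ vertices replacing $x$ is zero. So restriction to the old edges is a map
$\Flow(\Gamma')\to\Flow(\Gamma)$ of norm at most $1$.

Conversely, let $f\in\Flow(\Gamma)$. Let $a_i:=-f(e_i)$ be the amount that arrives at $x$ along $e_i$,
so that $\sum_ia_i=0$. Put
$$b_{ij}:=\frac1k\sum_{l>j}(a_i-a_l)\quad\text{for }0\le j\le k.$$
Then $b_{i0}=a_i$ and $b_{ik}=0$. Extend $f$ to $\Gamma'$ by sending $b_{ij}$ from $(i,j)$ to $(i,j+1)$, and
$(a_i-a_j)/k$ from $(i,j)$ to $(j,i)$. The second rule is antisymmetric in $i$ and $j$. The result is
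a flow because $b_{i,j-1}-b_{ij}=(a_i-a_j)/k$. It is linear in $f$, and has norm at most $2\|f\|$.
\end{proof}

\begin{proposition}\label{prop:universal_graph}
There is a connected subcubic graph $\Gamma$ with $J\prec_4\Flow(\Gamma)$.
\end{proposition}
\begin{proof}
Proposition~\ref{prop:arrangement} gives finite connected graphs $\Gamma_n$ with $E_n\prec_2\Flow(\Gamma_n)$.
Take their disjoint union, and join $\Gamma_n$ to $\Gamma_{n+1}$ by a single edge for each $n$. Every flow
vanishes on this edge, because it is the only edge leaving the finite set
$\Gamma_1\cup\cdots\cup\Gamma_n$. So the space of bounded flows on the resulting graph is the
$\ell^\infty$ sum of the $\Flow(\Gamma_n)$. Now apply Lemma~\ref{lem:subcubic}.
\end{proof}

\section{Covers of a fibered $3$-manifold}\label{sec:manifolds}

We now turn flows into bounded cohomology classes. All the constants in this section depend only on one
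closed $3$-manifold $M_0$, and not on the graph.

\subsection{The base manifold}

\begin{theorem}[Agol \cite{Agol}, Thm.~9.2]\label{thm:agol}
Every closed hyperbolic $3$-manifold has a finite cover that fibers over the circle, and a finite cover whose
fundamental group surjects onto a nonabelian free group.
\end{theorem}

\begin{lemma}\label{lem:base}
Every closed oriented hyperbolic $3$-manifold has a finite cover $M_0$ such that
\begin{enumerate}
\item $\pi_1(M_0)$ has a normal subgroup $\Sigma$, the fundamental group of a closed oriented surface of
positive genus, with $\pi_1(M_0)/\Sigma\cong\Z$; and
\item $M_0$ contains disjoint, closed, connected, two-sided surfaces $S_1,\ldots,S_5$ whose union has
connected complement.
\end{enumerate}
\end{lemma}
\begin{proof}
Both properties in Theorem~\ref{thm:agol} pass to further finite covers, and a nonabelian free group has
subgroups of finite index and arbitrarily large rank. So there is a fibered finite cover $M_0$ whose
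fundamental group surjects onto $F_5$. The fibration gives (1).

For (2), realize the surjection by a map from $M_0$ to a wedge of five circles, transverse to the
midpoints of the circles. The preimage of the midpoints is a closed two-sided surface. Consider its dual
graph, which has an edge for each component of the surface and a vertex for each complementary region.
The image in $F_5$ of a loop in $M_0$ is found by reading off its crossings with the surface. So the surjection
factors through the fundamental group of the dual graph, which therefore has rank at least $5$. Take the
components that correspond to five edges outside a spanning tree.
\end{proof}

Fix such a manifold $M_0$ for the rest of this section. Coorient each $S_s$, and give it the induced
orientation. Cutting $M_0$ along the five surfaces gives a compact connected oriented manifold $W$.
Each $S_s$ appears twice in $\partial W$: as $S_s^+$, where the coorientation points out of $W$,
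and as $S_s^-$, where it points in. Thus $\partial W=\sum_s(S_s^+-S_s^-)$.

\subsection{From flows to bounded classes}

We use the bounded classes obtained by integrating differential forms over geodesic simplices. These go
back to Gromov \cite{Gromov} and Barge--Ghys \cite{Barge_Ghys}; see \cite{DFH} for recent work on
noncompact manifolds.

\begin{proposition}\label{prop:flows_to_classes}
There is a constant $C$, depending only on $M_0$, with the following property. For every connected subcubic
graph $\Gamma$, there is a connected cover $M$ of $M_0$ with $\Flow(\Gamma)\prec_CH^2_b(M)$.

If $\Gamma$ is finite then the cover is finite, and moreover $\Flow(\Gamma)\prec_CH_2(M;\R)^*$, where
$H_2(M;\R)$ has the Gromov norm.
\end{proposition}
\begin{proof}
Each edge of $\Gamma$ meets at most four others. So we can color the edges with colors $s\in\{1,\ldots,5\}$
in such a way that adjacent edges have different colors. If the vertex $x$ lies on an edge of color $s$,
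let $\tau_sx$ be the other end of that edge. Otherwise let $\tau_sx=x$. Each $\tau_s$ is an involution
of the vertex set.

For a flow $f$, let $f(x,s)$ be its value on the edge of color $s$ leaving $x$, or $0$ if there is no
such edge. In this way bounded flows are identified with the bounded functions $f(x,s)$ that satisfy
\begin{equation}\label{eq:flow}
f(\tau_sx,s)=-f(x,s)\quad\text{and}\quad\sum_sf(x,s)=0.
\end{equation}

{\em The cover.} Take a copy $W_x$ of $W$ for each vertex $x$. For every $x$ and $s$, glue the component $S_s^+$ of
$\partial W_x$ to the component $S_s^-$ of $\partial W_{\tau_sx}$, and call the resulting surface $S_{x,s}$.
We obtain a connected covering space $M$ of $M_0$, whose degree is the number of vertices. Each
$S_{x,s}$ is a copy of $S_s$. The boundary of $W_x$ gives the relation
\begin{equation}\label{eq:relation}
\sum_s\bigl([S_{x,s}]-[S_{\tau_sx,s}]\bigr)=0\quad\text{in }H_2(M;\R).
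\end{equation}

{\em From classes to flows.} For $\alpha\in H^2_b(M)$, define
$$(B\alpha)(x,s):=\tfrac12\bigl\langle\alpha,\,[S_{x,s}]-[S_{\tau_sx,s}]\bigr\rangle.$$
This satisfies the first equation in \eqref{eq:flow} because $\tau_s$ is an involution, and the second
by \eqref{eq:relation}. Let $C_1$ be the largest Gromov norm of the fundamental class of one of the
five surfaces $S_s$. Then $\|B\alpha\|\le C_1\|\alpha\|$.

{\em From flows to forms.} Choose a $2$-form $\sigma_s$ on $S_s$ with integral $1$, and pull it back to a
product neighborhood of $S_s$ in $M_0$. Let $t\in\R^5$ satisfy $\sum_st_s=0$. We claim that there is a closed
$2$-form $\beta_t$ on $W$ which equals $t_s\sigma_s$ near $S_s^+$ and $-t_s\sigma_s$ near $S_s^-$, for every $s$.

To see this, use cutoff functions to find a form $\beta'$ with this behavior near $\partial W$. Then $d\beta'$
has compact support in the interior of $W$, and
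$$\int_Wd\beta'=\int_{\partial W}\beta'=2\sum_st_s=0.$$
Since $W$ is connected, $d\beta'=d\gamma$ for some form $\gamma$ with compact support in the interior. Put
$\beta_t=\beta'-\gamma$. By doing this for a basis of the hyperplane $\sum t_s=0$, we can make $\beta_t$
depend linearly on $t$. Then there is a constant $C_2$ such that the pointwise norm of $\beta_t$ is at most
$C_2\max_s|t_s|$.

Given $f\in\Flow(\Gamma)$, put the form $\beta_t$ with $t_s=f(x,s)$ on $W_x$. On the two sides of $S_{x,s}$
we see the forms $f(x,s)\sigma_s$ and $-f(\tau_sx,s)\sigma_s$, which agree by \eqref{eq:flow}. So we obtain a
smooth closed $2$-form $\omega_f$ on $M$. It is linear in $f$, its pointwise norm is at most $C_2\|f\|$, and
$$\int_{S_{x,s}}\omega_f=f(x,s).$$

{\em From forms to classes.} The manifold $M$ is complete and hyperbolic. Define a singular $2$-cochain $c_f$
by integrating $\omega_f$ over the geodesic straightening of each singular simplex. It is a cocycle by
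Stokes' theorem. A geodesic triangle has area less than $\pi$, so $\|c_f\|\le\pi C_2\|f\|$.

Let $Af:=[c_f]\in H^2_b(M)$. Straightening is chain homotopic to the identity, so
$\langle Af,[S_{x,s}]\rangle=f(x,s)$. By \eqref{eq:flow} it follows that $BAf=f$. This proves the first
assertion, with $C=\pi C_1C_2$.

Now suppose that $\Gamma$ is finite. The pairing defines a map $H^2_b(M)\to H_2(M;\R)^*$ of norm at most $1$.
The formula for $B$ makes sense on $H_2(M;\R)^*$, and has norm at most $C_1$ there. This proves the second
assertion.
\end{proof}

\subsection{Descending to a free subgroup}

So far we have not used the fibration. The next lemma is a standard averaging argument \cite{Gromov}.

\begin{lemma}\label{lem:averaging}
If $M'\to M$ is a regular covering with cyclic deck group (finite or infinite), then
$H^2_b(M)\prec_1H^2_b(M')$.
\end{lemma}
\begin{proof}
Choose an invariant mean on the deck group. Let $c$ be a bounded cochain on $M'$. For a singular simplex of $M$,
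the deck group permutes the lifts simply transitively, so we can take the mean of $c$ over the lifts. This
defines a bounded cochain on $M$. The lifts of a simplex correspond equivariantly to the lifts of any one
of its faces, so the operation commutes with $\delta$. It does not increase norms, and it is a left inverse
to pullback.
\end{proof}

\begin{theorem}\label{thm:free}
There are a countable free group $F$ and a constant $C$ with $J\prec_CQ(F)/H^1(F)$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:universal_graph} and \ref{prop:flows_to_classes}, there is a connected cover $M$ of
$M_0$ with $J\prec_CH^2_b(M)$ for some $C$. Let $H=\pi_1(M)$, regarded as a subgroup of $\pi_1(M_0)$.

Let $\Sigma$ be as in Lemma~\ref{lem:base}, and let $\Sigma_0$ be the kernel of a surjection $\Sigma\to\Z$. The
group $\Sigma_0$ is the fundamental group of a noncompact surface, so it is free. Hence $F:=H\cap\Sigma_0$
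is a countable free group. In the chain
$$H\supset H\cap\Sigma\supset F$$
each subgroup is normal in the previous one, and the quotient is a subgroup of $\Z$. Two applications of
Lemma~\ref{lem:averaging} give $H^2_b(M)\prec_1H^2_b(F)$. Finally, $H^2_b(F)$ is $2$-isomorphic to $Q(F)/H^1(F)$.
\end{proof}

\section{Acylindrically hyperbolic groups}\label{sec:extension}

The group $F$ of Theorem~\ref{thm:free} may have infinite rank. In this section we move its quasimorphisms
first to a free group of rank $3$, and then to an arbitrary acylindrically hyperbolic group. It is
essential that both steps are {\em linear}.

\subsection{Encoding a free group}

The following construction rewrites a word by a local rule. It is in the spirit of the
quasimorphisms between free groups studied by Hartnick--Schweitzer \cite{Hartnick_Schweitzer}.

\begin{lemma}\label{lem:encoding}
Let $F$ be a countable free group, let $F_3=\langle a,b,c\rangle$, and let $k$ be a positive integer. There are a homomorphism
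$\iota:F\to F_3$ and a map $\rho:F_3\to F$ with $\rho\circ\iota=\id$, and with the following property.
Suppose that $\phi\in Q(F)$ vanishes on a given free basis of $F$. Then $\psi:=\phi\circ\rho$ is an antisymmetric
quasimorphism with $D(\psi)\le6D(\phi)$, and $\psi$ vanishes on all words of length at most $k$.
\end{lemma}
\begin{proof}
Let $x_1,x_2,\ldots$ be the given basis, which may be finite or infinite. Put
$$u_i:=a\,c^{k+i}a\quad\text{and}\quad\iota(x_i):=b^i\,u_i\,b^i.$$
A {\em marker} in a reduced word $w\in F_3$ is an occurrence of some $u_i^{\pm1}$ as a subword. Two markers that share
two consecutive letters share a letter $c^{\pm1}$. They then contain the same maximal power of $c$, and so they
coincide. Thus the markers in $w$ are ordered from left to right, and any two consecutive letters of $w$ belong to at
most one marker.

Define $\rho(w)\in F$ to be the product, in order, of one letter $x_i^{\pm1}$ for each marker $u_i^{\pm1}$ in $w$.
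Then $\rho(w^{-1})=\rho(w)^{-1}$, and $\rho(w)=1$ if $w$ has length at most $k$.

If $g=x_{i_1}^{\epsilon_1}\cdots x_{i_n}^{\epsilon_n}$ is reduced, then
$$\iota(g)=b^{\epsilon_1i_1}\,u_{i_1}^{\epsilon_1}\,b^{\epsilon_1i_1+\epsilon_2i_2}\,u_{i_2}^{\epsilon_2}\cdots
u_{i_n}^{\epsilon_n}\,b^{\epsilon_ni_n}.$$
No exponent of $b$ is zero, because $g$ is reduced. So this word is reduced, and its markers are exactly the
ones displayed. Hence $\rho(\iota(g))=g$.

Suppose that $v$, $w$ and the concatenation $vw$ are reduced words. At most one marker of $vw$ has letters in both $v$ and $w$.
So $\rho(vw)=\rho(v)\,y\,\rho(w)$, where $y$ is trivial or of the form $x_i^{\pm1}$. Since $\phi(y)=0$, we get
\begin{equation}\label{eq:reduced_defect}
|\psi(vw)-\psi(v)-\psi(w)|\le2D(\phi).
\end{equation}
Any two elements of $F_3$ can be written as reduced concatenations $vt$ and $t^{-1}w$ in such a way that $vw$ is reduced.
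Apply \eqref{eq:reduced_defect} to these three concatenations, and use $\psi(t^{-1})=-\psi(t)$. This gives
$D(\psi)\le6D(\phi)$.
\end{proof}

\subsection{Extending quasimorphisms}

We need two results about {\em hyperbolically embedded} subgroups. They are used only in combination, so the definition
\cite{DGO} will play no role.

\begin{theorem}[Dahmani--Guirardel--Osin \cite{DGO}, Thm.~2.24; Osin \cite{Osin}, Thm.~1.2]\label{thm:DGO}
Every acylindrically hyperbolic group has a hyperbolically embedded subgroup of the form $F_3\times K$, where $K$
is finite.
\end{theorem}

\begin{theorem}[Hull--Osin \cite{Hull_Osin}, Thm.~4.2]\label{thm:hull_osin}
There is a universal constant $C_0$ with the following property. Let $H$ be a hyperbolically embedded subgroup of a
group $\Lambda$. Then there are a finite set $R\subset H$ and a linear map $\psi\mapsto\widehat\psi$, from antisymmetric
quasimorphisms on $H$ to antisymmetric quasimorphisms on $\Lambda$, such that $\widehat\psi|_H=\psi$ and
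$$D(\widehat\psi)\le C_0\Bigl(D(\psi)+\max_{h\in R}|\psi(h)|\Bigr).$$
\end{theorem}

\begin{proposition}\label{prop:extension}
There is a universal constant $C$ with the following property. If $F$ is a countable free group and $G$ has an
acylindrically hyperbolic quotient, then
$$Q(F)/H^1(F)\prec_CQ(G)/H^1(G)\quad\text{and}\quad Q(F)/H^1(F)\prec_CH^2_b(G).$$
\end{proposition}
\begin{proof}
Let $p:G\to\Lambda$ be a surjection onto an acylindrically hyperbolic group. Let $H=F_3\times K\subset\Lambda$ and
$R\subset H$ be given by Theorems~\ref{thm:DGO} and \ref{thm:hull_osin}. Choose $k$ so large that the $F_3$ coordinate
of each element of $R$ has length at most $k$. Fix a basis of $F$, and let $\iota$ and $\rho$ be given by
Lemma~\ref{lem:encoding}. Since $F$ is free, there is a homomorphism $j:F\to G$ with $p\circ j=\iota$.

Each class in $Q(F)/H^1(F)$ has a unique representative $\phi$ that vanishes on the basis, and this representative
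depends linearly on the class. Regard $\psi=\phi\circ\rho$ as a function on $H$ that ignores the $K$ coordinate. It
vanishes on $R$, so $D(\widehat\psi)\le6C_0D(\phi)$. Let $A\phi\in Q(G)$ be the homogenization of $\widehat\psi\circ p$.
Then $A$ is linear, and $D(A\phi)\le12C_0D(\phi)$. For $g\in F$ we have
$$(A\phi)(j(g))=\lim_{n\to\infty}\frac{\psi(\iota(g^n))}n=\lim_{n\to\infty}\frac{\phi(g^n)}n=\phi(g).$$
So $j^*A=\id$. Since $j^*$ does not increase defects, this proves the first relation.

For the second, consider the composition
$$Q(F)/H^1(F)\xrightarrow{\,A\,}Q(G)/H^1(G)\xrightarrow{\,\delta\,}H^2_b(G)\xrightarrow{\,j^*\,}H^2_b(F)
\xrightarrow{\,\delta^{-1}\,}Q(F)/H^1(F).$$
It is the identity, because $j^*$ commutes with $\delta$. Each of the four maps has universally bounded norm,
by the estimate above and Theorem~\ref{thm:background}.
\end{proof}

\subsection{The isomorphism type}

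We can now prove the main theorem.

\begin{theorem}[Isomorphism theorem]\label{thm:isomorphism}
There is a universal constant $C$ with the following property. Let $G$ be a countable group which
has an acylindrically hyperbolic quotient. Then $H^2_b(G)$ and $Q(G)/H^1(G)$ are both $C$-isomorphic
to Johnson's space $J$.
\end{theorem}
\begin{proof}
Let $Y$ be either of the two spaces. By Theorem~\ref{thm:free} and Proposition~\ref{prop:extension}, we have
$J\prec_{C'}Y$ for a constant $C'$ that does not depend on $G$. By Lemmas~\ref{lem:separable_predual} and
\ref{lem:johnson}, we have $Y\prec_2J$. The theorem follows from Lemma~\ref{lem:decomposition}.
\end{proof}

\begin{remark}
Countability was used only to show that $Y\prec_2J$. For an uncountable group with an acylindrically hyperbolic
quotient, $Y$ still contains a complemented copy of $J$.
\end{remark}

\begin{remark}
Calegari--Maher \cite{Calegari_Maher} proposed to use the geometry of $Q$ as an obstruction to the existence of
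homomorphisms. Theorem~\ref{thm:isomorphism} shows that among the groups considered here, no such obstruction can be read
from the isomorphism type of the Banach space. One has to use finer information, such as the way the group
sits inside the predual. Their growth rate of $\scl$ along a random walk is information of this kind.
\end{remark}

\section{Universality of unit balls}\label{sec:balls}

In this section we derive the remaining results stated in the introduction. Throughout, $G$ is a countable group
with an acylindrically hyperbolic quotient.

\subsection{The geometry of $H^2_b$}

\begin{corollary}[Universality]\label{cor:universality}
Let $Y$ be $H^2_b(G)$ or $Q(G)/H^1(G)$. Then
\begin{enumerate}
\item $Y$ contains a complemented copy of the dual of every separable Banach space;
\item $Y$ fails the approximation property;
\item $Y$ is not isomorphic to a complemented subspace of a Banach lattice;
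\item if $a_1,a_2,\ldots$ are bounded linear functionals that separate the points of $Y$, there are
$y\in Y$ and numbers $t_n$ with $|t_n|\le |a_n(y)|$, such that no $y'\in Y$ has $a_n(y')=t_n$ for
all $n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Item (1) follows from Theorem~\ref{thm:isomorphism} and Lemma~\ref{lem:johnson}.

The approximation property passes to complemented subspaces, and Enflo \cite{Enflo} constructed a separable reflexive
space without it. So (1) implies (2).

The space of bounded operators on $\ell^2$ is the dual of the separable space of trace class operators. By Gordon--Lewis
\cite{Gordon_Lewis}, it is not isomorphic to a complemented subspace of a Banach lattice. So (1) implies (3).

Suppose that (4) fails for some sequence $a_n$, and use the $a_n$ to regard $Y$ as a space of sequences. Then $Y$ is closed
under termwise multiplication by elements $m\in\ell^\infty$. By the closed graph theorem, the map $(m,y)\mapsto my$ is
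continuous in each variable. By the uniform boundedness principle it is therefore bounded. Hence
$y\mapsto\sup_{\|m\|\le1}\|my\|$ is an equivalent norm on $Y$. With this norm and the termwise order, $Y$ is a Banach lattice,
contrary to (3).
\end{proof}

\subsection{Sections of the scl unit ball}

For subspaces that are not required to be complemented, the constant can be improved to $1+\epsilon$ by a classical blocking argument.
We write $\ell^p_n$ for $\R^n$ with the $\ell^p$ norm.

\begin{lemma}[James \cite{James}, Giesy \cite{Giesy}]\label{lem:blocking}
Let $E$ be a finite dimensional normed space, and let $C\ge1$ and $\epsilon>0$. There is an integer $N$ such that every
normed space that is $C$-isomorphic to $\ell^\infty_N$ has a subspace $(1+\epsilon)$-isomorphic to $E$.
\end{lemma}
\begin{proof}
Up to arbitrarily small distortion, $E$ is a subspace of some $\ell^\infty_n$. So we may assume that $E=\ell^\infty_n$.
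Call a finite family of vectors $e_i$ {\em $K$-good} if $\|e_i\|\ge1$ for all $i$, and $\|\sum t_ie_i\|\le K\max|t_i|$ for
all scalars $t_i$. A space that is $C$-isomorphic to $\ell^\infty_N$ contains a $C$-good family of size $N$.

Divide a $K$-good family of size $k^2$ into $k$ blocks of size $k$. Either some block is $\sqrt K$-good, or each
block has a linear combination $f_j$, with coefficients in $[-1,1]$, such that $\|f_j\|>\sqrt K$. In the second case the vectors
$f_j/\sqrt K$ are $\sqrt K$-good. So for any $\eta>0$, by taking $N=n^{2^r}$ with $r$ large, we find a $(1+\eta)$-good family of
size $n$.

For such a family let $x=\sum t_ie_i$, and let $|t_j|$ be the largest of the $|t_i|$. The vector $2t_je_j-x$ has norm at most
$(1+\eta)|t_j|$. Hence $(1-\eta)|t_j|\le\|x\|\le(1+\eta)|t_j|$.
\end{proof}

\begin{theorem}[Unit ball theorem]\label{thm:unit_ball}
For every norm $\|\cdot\|$ on $\R^d$ and every $\epsilon>0$
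there are elements $g_1,\ldots,g_d\in[G,G]$ and a number $\lambda>0$ such that
$$\lambda\|t\|\le \scl\Bigl(\sum_i t_ig_i\Bigr)\le(1+\epsilon)\lambda\|t\| \quad\text{for all } t\in\R^d.$$
\end{theorem}
\begin{proof}
Let $X$ be the Banach space obtained from $(B_1^H(G),\scl)$ by dividing out the null vectors and completing. Then
$X^*=Q(G)/H^1(G)$. By Theorem~\ref{thm:isomorphism} and Lemma~\ref{lem:johnson}, there is a constant $C$ with
$\ell^1_N\prec_CX^*$ for every $N$. Taking adjoints gives $\ell^\infty_N\prec_CX^{**}$.

By the principle of local reflexivity \cite{Lindenstrauss_Rosenthal}, every finite dimensional subspace of $X^{**}$ is
$2$-isomorphic to a subspace of $X$. So Lemma~\ref{lem:blocking} gives $c_1,\ldots,c_d\in X$ such that the map
$t\mapsto\sum t_ic_i$ is a $(1+\epsilon/2)$-isomorphism from $(\R^d,\|\cdot\|)$ onto its image. After a sufficiently small
perturbation of the $c_i$, it is still a $(1+\epsilon)$-isomorphism.

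On chains with a given finite support, vanishing in $H_1(G;\R)$ is a rational linear condition. So the elements of $B_1(G)$
with rational coefficients are dense in $X$. Let $c=\sum_{j=1}^kr_jh_j$ be such an element. If the integer $n$ is sufficiently
divisible, then the product $g:=h_1^{nr_1}\cdots h_k^{nr_k}$ is defined and lies in $[G,G]$. Every $\phi\in Q(G)$ satisfies
$|\phi(g)-n\phi(c)|\le(k-1)D(\phi)$, so $\scl(g-nc)\le(k-1)/2$ by Bavard duality. Thus $\frac1ng\to c$ in $X$ as $n\to\infty$.

We may therefore replace each $c_i$ by a vector of the form $\frac1ng_i$, with $g_i\in[G,G]$ and the same $n$ for all $i$. The theorem follows.
\end{proof}

\subsection{The Thurston norm}

Thurston \cite{Thurston} defined a norm on the second homology of a closed oriented hyperbolic $3$-manifold, and showed that its
unit ball is a rational polytope. Gabai (\cite{Gabai}, Cor.~6.18) showed that this norm is half the Gromov norm.

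\begin{theorem}[Thurston norm theorem]\label{thm:thurston}
Let $N$ be a closed oriented hyperbolic $3$-manifold. For every finite dimensional normed space $E$
and every $\epsilon>0$ there is a finite cover $M$ of $N$ such that $H_2(M;\R)$, with the Thurston
norm, has a subspace $(1+\epsilon)$-isomorphic to $E$.
\end{theorem}
\begin{proof}
Choose the manifold $M_0$ of Lemma~\ref{lem:base} to be a cover of $N$. The norm of $\ell^1_n$ is integral. So by
Proposition~\ref{prop:arrangement}, Lemma~\ref{lem:subcubic} and Proposition~\ref{prop:flows_to_classes}, for each $n$ there is a finite
cover $M$ of $M_0$ with $\ell^1_n\prec_CH_2(M;\R)^*$, where $C$ does not depend on $n$. Taking adjoints gives
$\ell^\infty_n\prec_CH_2(M;\R)$ for the Gromov norm, and hence for the Thurston norm. Now take $n$ large and apply
Lemma~\ref{lem:blocking}.
\end{proof}

\subsection{Questions}\label{subsec:questions}

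Bestvina--Fujiwara \cite{Bestvina_Fujiwara} obtain infinite dimensionality under a hypothesis weaker than ours. They need only a
nonelementary action on a hyperbolic graph with two independent loxodromic elements that are inequivalent in their sense. What is missing
in that setting is a {\em linear} extension of quasimorphisms, as in Proposition~\ref{prop:extension}.

\begin{question}
Is $H^2_b(G)$ isomorphic to $J$ for every countable group with such an action?
\end{question}

In a free group, the unit ball of $\scl$ on the span of finitely many elements is a rational polytope \cite{Calegari_rational}.
Theorem~\ref{thm:unit_ball} shows that the polytopes which occur are dense up to scale, but it does not say which they are.

\begin{question}
Is every centrally symmetric rational polytope, up to a linear change of coordinates, the unit ball of $\scl$ on a subspace of $B_1^H(F_2)$?
\end{question}

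Finally, a Banach space is not determined by its dual.

\begin{question}
What is the isomorphism type of the completion of $B_1^H(F_2)$ in the $\scl$ norm?
\end{question}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning,
Doc. Math. {\bf 18} (2013), 1045--1087.

\bibitem{Ambrosio_Braides} L. Ambrosio and A. Braides, {\em Functionals defined on partitions in sets of finite perimeter II:
semicontinuity, relaxation and homogenization}, J. Math. Pures Appl. {\bf 69} (1990), 307--333.

\bibitem{Barge_Ghys} J. Barge and \'E. Ghys, {\em Surfaces et cohomologie born\'ee}, Invent. Math. {\bf 92} (1988), 509--526.

\bibitem{Bestvina_Fujiwara} M. Bestvina and K. Fujiwara, {\em Bounded cohomology of subgroups of mapping class groups},
Geom. Topol. {\bf 6} (2002), 69--89.

\bibitem{Brooks} R. Brooks, {\em Some remarks on bounded cohomology}, in Riemann surfaces and related topics,
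Ann. of Math. Stud. {\bf 97}, Princeton Univ. Press, 1981, 53--63.

\bibitem{Calegari_scl} D. Calegari, {\em scl}, MSJ Memoirs {\bf 20}, Mathematical Society of Japan, Tokyo, 2009.

\bibitem{Calegari_rational} D. Calegari, {\em Stable commutator length is rational in free groups},
J. Amer. Math. Soc. {\bf 22} (2009), 941--961.

\bibitem{Calegari_Maher} D. Calegari and J. Maher, {\em Statistics and compression of scl},
Ergodic Theory Dynam. Systems {\bf 35} (2015), 64--110.

\bibitem{Calegari_Walker} D. Calegari and A. Walker, {\em Random rigidity in the free group},
Geom. Topol. {\bf 17} (2013), 1707--1744.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, {\em Hyperbolically embedded subgroups and rotating families in groups
acting on hyperbolic spaces}, Mem. Amer. Math. Soc. {\bf 245} (2017), no. 1156.

\bibitem{DFH} G. M. Dall'Ara, R. Frigerio and E. Hadziosmanovic, {\em Bounded cohomology classes from differential forms},
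arXiv:2604.16289.

\bibitem{Enflo} P. Enflo, {\em A counterexample to the approximation problem in Banach spaces}, Acta Math. {\bf 130} (1973), 309--317.

\bibitem{Epstein_Fujiwara} D. B. A. Epstein and K. Fujiwara, {\em The second bounded cohomology of word-hyperbolic groups},
Topology {\bf 36} (1997), 1275--1289.

\bibitem{Fournier_Facio} F. Fournier-Facio, {\em Infinite sums of Brooks quasimorphisms and cup products in bounded cohomology},
arXiv:2002.10323.

\bibitem{Gabai} D. Gabai, {\em Foliations and the topology of $3$-manifolds}, J. Differential Geom. {\bf 18} (1983), 445--503.

\bibitem{Giesy} D. P. Giesy, {\em On a convexity condition in normed linear spaces}, Trans. Amer. Math. Soc. {\bf 125} (1966), 114--146.

\bibitem{Godefroy_Kalton} G. Godefroy and N. J. Kalton, {\em Lipschitz-free Banach spaces}, Studia Math. {\bf 159} (2003), 121--141.

\bibitem{Gordon_Lewis} Y. Gordon and D. R. Lewis, {\em Absolutely summing operators and local unconditional structures},
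Acta Math. {\bf 133} (1974), 27--48.

\bibitem{Grigorchuk} R. I. Grigorchuk, {\em Some results on bounded cohomology}, in Combinatorial and geometric group theory,
London Math. Soc. Lecture Note Ser. {\bf 204}, Cambridge Univ. Press, 1995, 111--163.

\bibitem{Gromov} M. Gromov, {\em Volume and bounded cohomology}, Publ. Math. IH\'ES {\bf 56} (1982), 5--99.

\bibitem{Hartnick_Schweitzer} T. Hartnick and P. Schweitzer, {\em On quasioutomorphism groups of free groups and their
transitivity properties}, J. Algebra {\bf 450} (2016), 242--281.

\bibitem{Hull_Osin} M. Hull and D. Osin, {\em Induced quasicocycles on groups with hyperbolically embedded subgroups},
Algebr. Geom. Topol. {\bf 13} (2013), 2635--2665.

\bibitem{James} R. C. James, {\em Uniformly non-square Banach spaces}, Ann. of Math. {\bf 80} (1964), 542--550.

\bibitem{Johnson} W. B. Johnson, {\em A complementary universal conjugate Banach space and its relation to the approximation problem},
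Israel J. Math. {\bf 13} (1972), 301--310.

\bibitem{Lindenstrauss} J. Lindenstrauss, {\em On nonlinear projections in Banach spaces}, Michigan Math. J. {\bf 11} (1964), 263--287.

\bibitem{Lindenstrauss_Rosenthal} J. Lindenstrauss and H. P. Rosenthal, {\em The $\mathcal L_p$ spaces},
Israel J. Math. {\bf 7} (1969), 325--349.

\bibitem{Matsumoto_Morita} S. Matsumoto and S. Morita, {\em Bounded cohomology of certain groups of homeomorphisms},
Proc. Amer. Math. Soc. {\bf 94} (1985), 539--544.

\bibitem{Osin} D. Osin, {\em Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. {\bf 368} (2016), 851--888.

\bibitem{Pelczynski} A. Pe\l czy\'nski, {\em Projections in certain Banach spaces}, Studia Math. {\bf 19} (1960), 209--228.

\bibitem{Rolli} P. Rolli, {\em Split quasicocycles}, arXiv:1305.0095.

\bibitem{Thurston} W. P. Thurston, {\em A norm for the homology of $3$-manifolds}, Mem. Amer. Math. Soc. {\bf 59} (1986), no. 339, 99--130.

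\end{thebibliography}

\end{document}
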